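\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\QZ}{\Q_p/\Z_p}
\newcommand{\et}{\mathrm{et}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lema}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[equation]{Definition}
\newtheorem{obs}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

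\title[Uniform denominators for the Adams decomposition]{Uniform denominators for the Adams decomposition of higher algebraic K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Adams operations, Chern character, motivic spectral sequence, Bott element}

\begin{document}

\begin{abstract}
Let $X$ be a regular noetherian scheme of dimension $d$ over a field $k$. We prove that the decomposition of $K_n(X)$ into motivic cohomology groups holds up to an explicit integer that depends only on $d$. In particular, the motivic spectral sequence degenerates and splits, in all degrees, at every prime $p>d+2$. In characteristic zero, the prime $2$ is treated only when $k$ contains all roots of unity of $2$-power order.
\end{abstract}
\maketitle

\section*{Introduction}

Let $X$ be a regular noetherian scheme of dimension $d$ over a field $k$. The Adams operations split the rational $K$-groups of $X$ into eigenspaces, and the Chern character identifies these with motivic cohomology:
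$$\ch:K_n(X)\otimes\Q\xrightarrow{\ \cong\ }\bigoplus_{i=0}^{n+d}H^{2i-n}(X,\Q(i)).$$
The integral groups need not be isomorphic, and one would like to know which denominators are required to compare them.

For $n=0$, Grothendieck's theory \cite{SGA6} gives denominators that depend only on $d$. Soul\'e \cite{Soule} bounded the denominators of the eigenspace decomposition of the higher $K$-groups, and Levine \cite{LevineRev} those of the comparison with higher Chow groups; see also \cite{GS}. These bounds come from separating the eigenvalues $a^i$ of the operations $\psi^a$, and so they involve all the primes up to roughly $n+d$. The method cannot do better: modulo $p$, the eigenvalues in weights $i$ and $i+p-1$ coincide.

More is known with finite coefficients. If the \'etale cohomological dimension of $X$ is finite, then only a bounded number of weights occur in each degree, as in Thomason's descent spectral sequence \cite{Thomason}. This number depends on $k$, and it is not bounded over fields of large transcendence degree. The closest earlier result is due to Kahn \cite{Kahn}. For fields and semi-local rings he defined \emph{anti-Chern classes} from \'etale cohomology to $K$-theory with finite coefficients, by transferring products of symbols and Bott elements from cyclotomic extensions. Granting the Bloch--Kato conjecture, now a theorem, they decompose the $K$-groups of a field with odd finite coefficients. To our knowledge, it has remained open whether the denominators for an arbitrary $X$ must grow with $n$.

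We show that they do not. Let $w_r$ be the largest integer that divides $a^M(a^r-1)$ for all $a\in\Z$ and $M\gg0$. Thus $w_1=2$, $w_2=24$, $w_3=2$, $w_4=240$, and a prime $p$ divides $w_r$ exactly when $p-1$ divides $r$. Put
$$N(d)=(w_1w_2\cdots w_{d+1})^{44}.$$
Let $p$ be a prime. If $p=2$ and $k$ has characteristic zero, assume that $k$ contains all roots of unity of $2$-power order. We construct, for every $n$, natural homomorphisms
$$K_n(X)_{(p)}\ \rightleftarrows\ \bigoplus_iH^{2i-n}(X,\Z(i))_{(p)},$$
compatible with the motivic filtration, whose two composites are multiplication by $N(d)^2$ (\textbf{Theorem \ref{main}}). They are isomorphisms if $p>d+2$ (\textbf{Corollary \ref{large}}). It follows that $N(d)\ch$ is integral and that $N(d)$ kills every differential of the motivic spectral sequence (\textbf{Corollary \ref{global}}).

Any such constant has to be a multiple of $d!$ (\textbf{Example \ref{lower}}). So the primes $p\le d$ are necessary and the primes $p>d+2$ are not. We do not decide the values $p=d+1$ and $p=d+2$, nor the excluded case of the prime $2$. The exponent $44$ has not been optimized.

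The proof rests on one observation. With torsion coefficients, a class of any weight is a twisted Bott multiple of a class in some group $H^m(X,\Z(m))$, and in the $K$-theoretic degree of the latter only $d$ higher weights occur. The Adams operations are then needed only on a short \emph{window} of weights. To exploit this over an arbitrary field, we lift Kahn's use of cyclotomic extensions to a tower of filtered spectra (\textbf{Proposition \ref{tower}}). The cones that enter its definition are modelled on Quillen's fibre of $\psi^q-1$ \cite{Quillen} and on the secondary transfer of Dwyer, Friedlander, Snaith and Thomason \cite{DFST}.

An induction over the weights would still lose a factor at each step. We avoid it by writing $K$-theory, in the relevant degrees, as the cofibre of a single map between two direct sums of windows (\textbf{Lemma \ref{zigzag}}). The denominators are then incurred only once (\textbf{Proposition \ref{torsion}}).

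\medskip
Section 1 collects the results on the motivic filtration that we use, together with a lemma on filtered objects. Section 2 contains the construction of the tower. In Section 3 we obtain the decomposition with coefficients in $\QZ$. In Section 4 it is glued to the rational decomposition, and the consequences are drawn.

\section{The motivic filtration}

\subsection{Notation}\label{notation}
Fix a field $k$, a prime $p$ and an integer $d\ge0$. We assume throughout:
\begin{equation}\label{hyp}
\text{if $p=2$ and $\operatorname{char}k=0$, then $\Q(\mu_{2^\infty})\subset k$.}
\end{equation}
Let $k_0=\Q(\mu_{2^\infty})$ in this case, and let $k_0$ be the prime field of $k$ otherwise. If $p\ne\operatorname{char}k$, the $p$-cohomological dimension of $k_0$ is at most $2$, and it is at most $1$ when $p=2$.

Groups and spectra are localized at $p$, unless otherwise stated. For $p$ odd, let $g>1$ be an integer that generates $(\Z/p^2)^\times$. For $p=2$, let $g=3$. Then $g^r-1$ and $w_r$ have the same $p$-adic valuation. We set
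$$w=\prod_{r=1}^{d+1}(1-g^r).$$

Let $\cP$ be the stable $\infty$-category of presheaves of $p$-local spectra on the regular noetherian $k$-schemes of dimension at most $d$, in some universe. Homotopy groups and truncations in $\cP$ are taken objectwise. An object is \emph{$m$-connective} if its homotopy groups vanish in degrees less than $m$. We write $[A,B]$ for the group of homotopy classes of maps. Equalities between maps are meant in the homotopy category.

\subsection{Motivic spectra}
An object $E$ of the stable motivic homotopy category $\SH(k_0)$ defines an object of $\cP$, by pulling back to $X$ and taking sections. The resulting presheaf satisfies Zariski descent and commutes with filtered colimits of rings. Recall that a regular noetherian $k_0$-algebra is a filtered colimit of smooth ones \cite{Popescu}.

Let $K\in\SH(k_0)$ represent algebraic $K$-theory, and let $F^m=f_mK$ be its slice filtration. We use the following known results.

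\begin{theo}\label{known}\leavevmode
\begin{enumerate}[(i)]
\item \textup{(\cite{LevineTower})} There are equivalences $\gr^mF\simeq\Z(m)[2m]$. For $Y$ smooth over $k_0$, we have $F^0(Y)=K(Y)$, and $F^m(Y)$ is $(m-\dim Y)$-connective.
\item \textup{(\cite{Riou,GepnerSnaith})} The Adams operation $\psi^g$ is induced by an endomorphism $\psi$ of $K$ which is multiplicative up to homotopy. It acts on $\gr^mF$ by $g^m$.
\item \textup{(\cite{Voevodsky,GL2})} If $p\ne\operatorname{char}k_0$, the cone of $\Z(m)\to\Z(m)_{\et}$ has cohomology sheaves only in degrees $\ge m+2$. Here $C_{\et}$ is the derived direct image, on the Nisnevich site, of the \'etale sheafification of $C$.
\item \textup{(\cite{GL1})} If $p=\operatorname{char}k_0$, the complex of sheaves $\Z/p^\nu(m)$ is concentrated in degree $m$.
\end{enumerate}
\end{theo}

Thus $\pi_nF^0(X)=K_n(X)$ and $\pi_n\gr^iF(X)=H^{2i-n}(X,\Z(i))$. The latter group is zero for $i<0$.

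\begin{lema}\label{conn}
The object $F^m$ of $\cP$ is $(m-d)$-connective.
\end{lema}
\begin{proof}
The cohomology sheaves of $\Z(l)$ vanish above degree $l$. By Theorem \ref{known}(i), $F^m$ is therefore $m$-connective on the local rings of smooth $k_0$-schemes. By passage to the limit, the same holds on regular local $k_0$-algebras. The lemma follows by Zariski descent.
\end{proof}

Since $F^1\otimes F^m$ is $(m+1)$-effective, the product of $K$ lifts uniquely to a map of filtered objects
\begin{equation}\label{product}
F^1\otimes F^\bullet\longrightarrow F^{\bullet+1}.
\end{equation}
By uniqueness, this map intertwines $\psi\otimes\psi$ and $\psi$. On graded pieces it factors through the product $\Z(1)\otimes\Z(m)\to\Z(m+1)$, up to a unit.

\subsection{Filtered objects with an Adams operator}
A filtered object of $\cP$ is a sequence $\cdots\to A^{m+1}\to A^m\to\cdots$. It \emph{has weights in $[a,b]$} if $A^m=0$ for $m>b$ and $\gr^mA=0$ for $m<a$. Its homotopy groups are then those of $A^a$.

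\begin{df}
A \emph{weighted object} is a filtered object $A$ with weights in a finite interval, together with a filtered endomorphism $\Psi$ that acts on $\gr^mA$ by $g^m$. A filtered map between weighted objects is \emph{equivariant} if it commutes with $\Psi$ up to filtered homotopy.
\end{df}

As $g$ is a unit, $\Psi$ is an equivalence. We regard $\gr A=\bigoplus_m\gr^mA$ as a weighted object, with the split filtration and with $\Psi=\bigoplus_m g^m$. The next lemma is a form of the classical eigenvalue argument.

\begin{lema}\label{eigen}
Let $A$ and $B$ be weighted objects, with the weights of $A$ at least $a$ and those of $B$ at most $a+\ell$. Put $z=\prod_{r=1}^{\ell}(1-g^r)$.
\begin{enumerate}[(i)]
\item For every graded map $\varphi:\gr A\to\gr B$, there is an equivariant map $h:A\to B$ with $\gr h=z^2\varphi$.
\item If $h:A\to B$ is equivariant and $\gr h=0$, then $zh=0$.
\end{enumerate}
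\end{lema}
\begin{proof}
The spectrum $M^0$ of filtered maps is filtered by the spectra $M^r=\map(A^\bullet,B^{\bullet+r})$. We have $M^r=0$ for $r>\ell$, and
$$M^r/M^{r+1}\simeq\prod_m\map(\gr^mA,\gr^{m+r}B).$$
The operator $\sigma(h)=\Psi h\Psi^{-1}$ acts on this quotient by $g^r$. Hence the operator $P=\prod_{r=1}^\ell(\sigma-g^r)$ kills $\pi_*M^1$, and it acts on $\pi_*(M^0/M^1)$ by $z$.

The boundary of $z\varphi=P\varphi$ in $\pi_{-1}M^1$ is thus zero, and $z\varphi$ lifts to some $h_0\in\pi_0M^0$. Take $h=Ph_0$. Since $(\sigma-1)h_0$ comes from $\pi_0M^1$, we have $(\sigma-1)h=0$. This proves (i). In (ii), the map $h$ comes from $\pi_0M^1$, and so $zh=Ph=0$.
\end{proof}

\begin{cor}\label{isog}
If $A$ has weights in $[a,a+\ell]$, there are equivariant maps $u:\gr A\to A$ and $v:A\to\gr A$ such that
$$\gr u=\gr v=z^2,\qquad z\,uv=z^5,\qquad z\,vu=z^5.$$
\end{cor}
\begin{proof}
Apply (i) to the identity of $\gr A$, and (ii) to $uv-z^4$ and $vu-z^4$.
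\end{proof}

\section{A tower of twisted Bott maps}

\subsection{Idea of the construction}
Suppose for a moment that $p$ is odd and that $k$ contains a primitive $p$-th root of unity. The powers of the Bott element give maps
$$F^{i-j}/p\,[2j]\longrightarrow F^i/p.$$
Let $i\le n$ and take $j=n-i$. By Theorem \ref{known}(iii), this map is an isomorphism on $\pi_n$ of the lowest graded piece. By Lemma \ref{conn}, only $d$ further graded pieces of the source contribute to $\pi_n$, however large $n$ is. So a class of weight $i$ can be lifted in the source, by Lemma \ref{eigen}, with a denominator that depends only on $d$.

A general field has no Bott element. We replace the Moore spectrum by a sequence of Artin motivic spectra $T_j$, which realize the Galois modules $\QZ(j)$. The Bott element becomes a map from $T_j[2]$ to $T_{j-1}\otimes F^1$. In the next two subsections we assume that $p\ne\operatorname{char}k$.

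\subsection{Definition of the objects $T_j$}
Let $T_0=\mathbf 1/p^\infty$ be the Moore spectrum of $\QZ$. If $k_0=\Q(\mu_{2^\infty})$, put $T_j=T_0$ for every $j$.

Otherwise $k_0=\F_q$ with $q$ prime, or $k_0=\Q$, in which case we put $q=g$. Let $k_\nu=k_0(\mu_{p^\nu})$. The Galois group $\Gamma$ of $\bigcup_\nu k_\nu$ is topologically generated by the element $\gamma$ that acts on $\mu_{p^\infty}$ by $\zeta\mapsto\zeta^q$. Let
$$R=\colim_\nu\ (\Spec k_\nu\to\Spec k_0)_*\mathbf 1,$$
so that $(R\otimes E)(X)=\colim_\nu E(X\otimes_{k_0}k_\nu)$. The \'etale sheaf attached to $R\otimes\Z$ is the module of locally constant functions on $\Gamma$. The group $\Gamma$ acts on $R$. Let $\tilde\gamma$ be the automorphism, given by $\gamma$ or by its inverse, that acts on this module as the Galois element $\gamma$ does. For $j\ge1$ we define
$$T_j=\cofib(\tilde\gamma-q^j:R\to R).$$

In all cases, $T_j$ is built by colimits from the suspension spectra of finite extensions of $k_0$. For $m\geq 0$ we regard $T_j\otimes\Z(m)$ as a complex of sheaves with transfers.

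\begin{lema}\label{BL}
Let $j,m\ge0$. The \'etale sheafification of $T_j\otimes\Z(m)$ is $\QZ(j+m)$. The cone of
$$T_j\otimes\Z(m)\longrightarrow(T_j\otimes\Z(m))_{\et}$$
has cohomology sheaves only in degrees $\ge m+1$.
\end{lema}
\begin{proof}
It is enough to prove the first assertion for $m=0$, and it is clear if $T_j=T_0$. Otherwise, let $M=[k_\nu:k_0]$. Multiplication by $\gamma-q^j$ is injective on $\Z_{(p)}[\gamma]/(\gamma^M-1)$, and its cokernel is $\Z_{(p)}/(q^{jM}-1)$. This is a cyclic group of order at least $p^\nu$, on which $\gamma$ acts by $q^j$. The transition maps are injective by the snake lemma, since $\gamma-q^j$ is injective on every lattice on which $\gamma$ has finite order. Hence the colimit is $\QZ(j)$.

The bound in Theorem \ref{known}(iii) is preserved by finite \'etale direct images and by filtered colimits. The latter commute with $(-)_{\et}$, because $k_0$ has finite $p$-cohomological dimension. Passing to a cofibre lowers the bound by one.
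\end{proof}

\subsection{Definition of the twisted Bott maps}

\begin{lema}\label{bott}
For every $j\ge1$ there is a map
$$e_j:T_j[2]\longrightarrow T_{j-1}\otimes F^1$$
such that $(1\otimes\psi)e_j=ge_j$, and such that the induced map $\bar e_j:T_j\otimes\Z\to T_{j-1}\otimes\Z(1)$ is an equivalence for the \'etale topology.
\end{lema}
\begin{proof}
\'Etale sheafification gives homomorphisms to $\Ext$ groups of discrete Galois modules over $k_0$,
\begin{equation}\label{ext}
[T_j,T_{j-1}\otimes\Z(m)[s]]\longrightarrow\Ext^s(\QZ(j),\QZ(j-1+m)).
\end{equation}
By Lemma \ref{BL}, they are bijective for $s\le m$. For $m\ge2$ they are bijective for all $s$. Indeed, on a finite extension of $k_0$ the two complexes of that lemma then have no cohomology above degree $m$, so they agree.

Let $\delta\le2$ be the $p$-cohomological dimension of $k_0$. The right hand side of \eqref{ext} is the cohomology of $R\lim_\nu R\Gamma(k_0,\mu_{p^\nu}^{\otimes(m-1)})$. It vanishes for $s>\delta$, because the transition maps are surjective on $H^\delta$.

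Consider now the spectra $M^m=\map(T_j[2],T_{j-1}\otimes F^m)$. Their limit is zero, since $T_{j-1}\otimes F^m$ is $m$-connective on the finite extensions of $k_0$. By the above, $M^m/M^{m+1}$ is $(2m-2-\delta)$-connective for $m\ge2$. It follows that $\pi_{-1}M^2=0$ and $\pi_0M^2=\pi_0(M^2/M^3)$. We obtain an exact sequence
$$\pi_0(M^2/M^3)\longrightarrow\pi_0M^1\longrightarrow\Hom(\QZ(j),\QZ(j))\longrightarrow0,$$
in which $\psi$ acts by $g^2$ on the first group and by $g$ on the third. Let $e$ be a lift of the identity. If $p=2$, then $\delta\le1$, the first group is zero, and we take $e_j=e$. If $p$ is odd, then $g^2-g$ is a unit, and we take $e_j=e-(g^2-g)^{-1}(\psi-g)e$.
\end{proof}

\subsection{The tower}
From now on, $p$ may be equal to the characteristic of $k$.

\begin{prop}\label{tower}
There is a sequence of filtered objects of $\cP$,
$$\cdots\to Q_2^\bullet\to Q_1^\bullet\to Q_0^\bullet=F^\bullet/p^\infty,$$
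with the following properties.
\begin{enumerate}[(i)]
\item Each $Q_j$ has a filtered endomorphism $\Psi$, equal to $\psi$ for $j=0$, that acts on $\gr^iQ_j$ by $g^i$. The maps of the sequence commute with $\Psi$ up to filtered homotopy.
\item The object $Q_j^i$ is $(i+j-d)$-connective.
\item For $j\ge1$, the cofibre of $\gr^iQ_j\to\gr^iQ_0$ has homotopy groups only in degrees $\le i+j-1$.
\end{enumerate}
\end{prop}
\begin{proof}
If $p=\operatorname{char}k$, take $Q_j=0$ for $j\ge1$. Then (iii) holds by Theorem \ref{known}(iv).

If $p\neq\operatorname{char}k$, put
$$Q_j^i=T_j\otimes F^{i-j}[2j],\qquad\Psi=g^j(1\otimes\psi),$$
and let $Q_j\to Q_{j-1}$ be $e_j\otimes1$ followed by the product \eqref{product}. Property (i) follows from the equality $(1\otimes\psi)e_j=ge_j$. Property (ii) follows from Lemma \ref{conn}, applied to the schemes $X\otimes_{k_0}k_\nu$, since colimits preserve connectivity.

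Put $m=i-j$. The map $\gr^iQ_j\to\gr^iQ_{j-1}$ is the shift by $2i$ of a map
$$T_j\otimes\Z(m)\longrightarrow T_{j-1}\otimes\Z(m+1).$$
If $m\geq0$, this is $\bar e_j\otimes\Z(m)$ up to a unit, and so it is an \'etale equivalence. Its cone is then the fibre of the map between the two cones of Lemma \ref{BL}, and lies in cohomological degrees $\ge m+1$. If $m<0$, the same bound holds on sections, because those of the source vanish and those of the target lie in degrees $\ge0$. The bound passes from smooth schemes to regular ones by continuity and Zariski descent. After the shift, the cone lies in homotopical degrees $\le2i-m-1=i+j-1$. Now (iii) follows by induction on $j$.
\end{proof}

\section{The decomposition with torsion coefficients}

Fix $n\ge0$. We write $j(i)=\max(n-i,0)$, and $\tau=\tau_{\ge n}\tau_{\le n+1}$. The projection from the $i$-th step of a filtration to its $i$-th graded piece is always denoted by $\eps$.

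\subsection{A zigzag of windows}
For $i\ge0$, let
$$A_i=Q_{j(i)}^{i+1},\qquad B_i=Q_{j(i)}^i,\qquad S_i=\gr^iQ_{j(i)}.$$
The filtration gives a map $\iota_i:A_i\to B_i$, with cofibre $S_i$. The tower gives a map $\beta_i:A_i\to B_{i+1}$, which is the identity for $i\ge n$. For $b\ge0$, let $Z_b$ be the colimit of the diagram
$$B_b\xleftarrow{\ \iota_b\ }A_b\xrightarrow{\ \beta_b\ }B_{b+1}\xleftarrow{\ \iota_{b+1}\ }A_{b+1}\xrightarrow{\ \beta_{b+1}\ }\cdots.$$
Thus there is a cofibre sequence
\begin{equation}\label{cofibre}
\bigoplus_{i\ge b}A_i\xrightarrow{\ \alpha=\iota-\beta\ }\bigoplus_{i\ge b}B_i\longrightarrow Z_b.
\end{equation}
The zigzag is part of the diagram $(Q_j^i)_{i\ge b,\,j\ge0}$, and so $Z_b$ maps to $Q_0^b$.

\begin{lema}\label{zigzag}
The maps $S_b\to\gr^bQ_0$ and $Z_b\to Q_0^b$ are isomorphisms on $\pi_m$ for $m\ge n$.
\end{lema}
\begin{proof}
We show that both cofibres lie in degrees $\le n-1$. For $b\ge n$ the two maps are equivalences. For $b<n$, the claim for the first map is Proposition \ref{tower}(iii). The cofibre sequence $Z_{b+1}\to Z_b\to S_b$ maps to $Q_0^{b+1}\to Q_0^b\to\gr^bQ_0$, and the claim for the second map follows by descending induction on $b$.
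\end{proof}

The objects $A_i$ and $B_i$ inherit a filtration from $Q_{j(i)}$. We define the \emph{windows}
$$\bar A_i=A_i/Q_{j(i)}^{i+d+3},\qquad\bar B_i=B_i/Q_{j(i)}^{i+d+2}.$$
They are weighted objects, with weights in $[i+1,i+d+2]$ and in $[i,i+d+1]$ respectively. The maps $\iota_i$ and $\beta_i$ induce equivariant maps between them. Since $i+j(i)\ge n$, Proposition \ref{tower}(ii) shows that
\begin{equation}\label{high}
Q_{j(i)}^l\text{ and }\gr^lQ_{j(i)}\text{ are $(n+2)$-connective for }l\ge i+d+2.
\end{equation}
Hence the passage to the windows does not change the homotopy groups in degrees $\le n+1$.

\subsection{Lifting the graded pieces}

\begin{prop}\label{torsion}
There are maps $t_i:\tau\gr^iQ_0\to\tau Q_0^i$, for $i\ge0$, such that
$$\eps t_i=w^2,\qquad\Psi t_i=g^it_i,$$
and with the following property. For every $b\ge0$ and $m\in\{n,n+1\}$, the homomorphism
$$\sum_{i\ge b}t_i:\bigoplus_{i\ge b}\pi_m\gr^iQ_0\longrightarrow\pi_mQ_0^b$$
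has its kernel killed by $w^{10}$ and its cokernel killed by $w^{20}$.
\end{prop}
\begin{proof}
We apply Lemma \ref{eigen} and Corollary \ref{isog} with $\ell=d+1$, so that $z=w$. Regard $S_i$ as a weighted object concentrated in weight $i$. There is an equivariant map $h_i:S_i\to\bar B_i$ that induces $w^2$ in weight $i$. Using Lemma \ref{zigzag} and \eqref{high}, we define $t_i$ as the composite
$$\tau\gr^iQ_0\simeq\tau S_i\xrightarrow{\ h_i\ }\tau\bar B_i\simeq\tau B_i\longrightarrow\tau Q_0^i.$$
The two identities are clear.

Fix $b$, and let $\bar A$, $\bar B$ and $S$ be the direct sums over $i\ge b$. We claim that the kernel and the cokernel of
$$\theta=(\alpha,h):\pi_m\bar A\oplus\pi_mS\longrightarrow\pi_m\bar B$$
are killed by $w^{10}$ for all $m\le n+1$.

Consider first the graded analogue
$$\theta_0=(\gr\alpha,\mathrm{incl}):\pi_m\gr\bar A\oplus\pi_mS\longrightarrow\pi_m\gr\bar B.$$
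In weight $l$, its target is the sum of the groups $\pi_m\gr^lQ_{j(i)}$ over the indices $i\ge b$ with $l-d-1\le i\le l$. Its source has the same summands: those with $i<l$ come from $\bar A_i$, and the one with $i=l$ comes from $S_l$. The one further summand of the source, with $i=l-d-2$, is zero by \eqref{high}. The matrix of $\theta_0$ is triangular with identities on the diagonal. Hence $\theta_0$ is an isomorphism.

Apply Corollary \ref{isog} to each window separately, to get $u_i:\gr\bar A_i\to\bar A_i$ and $v_i:\bar B_i\to\gr\bar B_i$. On homotopy groups, put $U=(\bigoplus u_i)\oplus\mathrm{id}_S$ and $V=\bigoplus v_i$. There are $U'$ and $V'$ such that $UU'$, $U'U$, $VV'$ and $V'V$ are all multiplication by $w^5$. The entries of $V\theta U$ are induced by the maps
$$v_i\iota_iu_i,\qquad-v_{i+1}\beta_iu_i,\qquad v_ih_i.$$
Each of them is equivariant, and its associated graded map is $w^4$ times the corresponding entry of $\theta_0$. In each case the weights of the target exceed those of the source by at most $d+1$. Lemma \ref{eigen}(ii), applied entry by entry, gives
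$$w\,V\theta U=w^5\theta_0.$$
Put $\theta'=w^6\,U\theta_0^{-1}V$. Multiplying the last equality by $V'$ on the left, or by $U'$ on the right, we find $\theta\theta'=w^{10}$ and $\theta'\theta=w^{10}$. This proves the claim.

Let now $m\in\{n,n+1\}$. By \eqref{cofibre}, \eqref{high} and Lemma \ref{zigzag}, there is an exact sequence
$$\pi_m\bar A\xrightarrow{\ \alpha\ }\pi_m\bar B\longrightarrow\pi_mQ_0^b\longrightarrow\pi_{m-1}\bar A\xrightarrow{\ \alpha\ }\pi_{m-1}\bar B.$$
If $x\in\pi_mS$ maps to zero in $\pi_mQ_0^b$, then $h(x)=\alpha(a)$ for some $a$. Thus $\theta(-a,x)=0$, and $w^{10}x=0$. If $y\in\pi_mQ_0^b$, then $w^{10}y$ comes from $\pi_m\bar B$, because $w^{10}$ kills the kernel of $\alpha$. Since $w^{10}$ also kills the cokernel of $\theta$, the element $w^{20}y$ comes from $\pi_mS$.
\end{proof}

\section{The decomposition with integral coefficients}

We keep $n$ fixed, and denote by $H_i=\pi_n\gr^iF$ the presheaf $H^{2i-n}(-,\Z(i))$.

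\subsection{Gluing with the rational decomposition}
Put
$$C^i=\tau F^i_\Q,\qquad D^i=\tau Q_0^i,\qquad C_i=\tau\gr^iF_\Q,\qquad D_i=\tau\gr^iQ_0.$$
The fibre sequence $F^i\to F^i_\Q\to Q_0^i$ identifies $\pi_nF^i$ with $\pi_n$ of the fibre of $C^i\to D^i$. It gives an exact sequence
\begin{equation}\label{five}
\pi_{n+1}C^i\to\pi_{n+1}D^i\xrightarrow{\ \partial\ }\pi_nF^i\xrightarrow{\ \rho\ }\pi_nC^i\to\pi_nD^i.
\end{equation}
The same holds for $H_i$, with $C_i$ and $D_i$.

\begin{lema}\label{rational}
Let $E$ be a rational object of $\cP$. The $\Q$-vector space $[E,D^i]$ is a direct sum of eigenspaces of $\Psi$, with eigenvalues $g^l$, $l\ge i$. The map $\eps$ sends the eigenspace of $g^i$ isomorphically onto $[E,D_i]$, and it kills the others. The same statements hold for $[E,C^i]$, and for $\Hom(G,\pi_{n+1}D^i)$ if $G$ is a presheaf of $\Q$-vector spaces.
\end{lema}
\begin{proof}
Dividing $Q_0^i$ or $F^i_\Q$ by a sufficiently high step of its filtration gives a weighted object, and does not change the truncation. Apply Corollary \ref{isog} to this object. The integer $z$ now depends on $n$, but it is invertible on the groups in question.
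\end{proof}

\begin{prop}\label{integral}
There are morphisms of presheaves $\sigma_i:H_i\to\pi_nF^i$ such that
$$\eps\sigma_i=w^4,\qquad\psi\sigma_i=g^i\sigma_i,$$
and such that, for every $b\ge0$, the morphism $\sum\sigma_i:\bigoplus_{i\ge b}H_i\to\pi_nF^b$ has its kernel killed by $w^{12}$ and its cokernel killed by $w^{32}$.
\end{prop}
\begin{proof}
By Lemma \ref{rational}, there is a unique $r_i:C_i\to C^i$ with $\Psi r_i=g^ir_i$ and $\eps r_i=w^2$. The two composites
$$C_i\xrightarrow{\ r_i\ }C^i\to D^i\qquad\text{and}\qquad C_i\to D_i\xrightarrow{\ t_i\ }D^i$$
have eigenvalue $g^i$ and the same image under $\eps$. By the same lemma, they are homotopic. A choice of homotopy gives a morphism of arrows from $C_i\to D_i$ to $C^i\to D^i$. On $\pi_n$ of the fibres it induces a morphism $\sigma_i':H_i\to\pi_nF^i$ with
\begin{equation}\label{compat}
\sigma_i'\partial=\partial t_i,\qquad\rho\sigma_i'=r_i\rho.
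\end{equation}

A morphism of arrows from $C\to D$ to $C'\to D'$ which is null on both terms comes from $[C[1],D']$. It therefore acts on $\pi_n$ of the fibres as $\partial\lambda\rho$, for some $\lambda:\pi_nC\to\pi_{n+1}D'$. Hence
$$\eps\sigma_i'-w^2=\partial\lambda\rho,\qquad(\psi-g^i)\sigma_i'=\partial\mu\rho,$$
for some $\lambda:\pi_nC_i\to\pi_{n+1}D_i$ and $\mu:\pi_nC_i\to\pi_{n+1}D^i$. By Lemma \ref{rational} we can write $\mu=\mu_0+(\Psi-g^i)\mu_1$, where $\Psi\mu_0=g^i\mu_0$ and $\eps\mu_1=0$. We replace $\sigma_i'$ by
$$\sigma_i'-\partial\,(w^{-2}t_i\lambda+\mu_1)\,\rho,$$
where the division by $w^2$ is performed in $\pi_nC_i$. The equalities \eqref{compat} still hold, since $\rho\partial=0$. Moreover, we now have
$$\eps\sigma_i'=w^2,\qquad(\psi-g^i)\sigma_i'=\partial\mu_0\rho.$$
Applying $\eps$ to the second equality gives $\partial\eps\mu_0\rho=0$. Lemma \ref{rational} shows that $w^2\mu_0=t_i\eps\mu_0$. Therefore
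$$w^2\,\partial\mu_0\rho=\partial t_i\eps\mu_0\rho=\sigma_i'\,\partial\eps\mu_0\rho=0,$$
and $\sigma_i=w^2\sigma_i'$ satisfies the two identities of the statement.

Finally, the maps $r_i$, $t_i$ and $\sigma_i'$ define a morphism to the exact sequence \eqref{five} for $F^b$, from the sum over $i\ge b$ of the corresponding sequences for $H_i$. It is an isomorphism on the two rational terms. By Proposition \ref{torsion} and the diagram chase of the five lemma, the kernel of $\sum\sigma_i'$ is killed by $w^{10}$, and its cokernel by $w^{20}\cdot w^{10}$. The bounds for $\sum\sigma_i$ follow.
\end{proof}

\subsection{The main theorem}

\begin{theo}\label{main}
Let $k$ be a field and $p$ a prime satisfying \eqref{hyp}. Let $d\ge0$ and $N=N(d)$. For all $n,i\ge0$ and every regular noetherian $k$-scheme $X$ of dimension at most $d$, there are homomorphisms, natural in $X$,
\begin{align*}
s_i&:H^{2i-n}(X,\Z(i))_{(p)}\longrightarrow\pi_nF^i(X),\\
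c_i&:K_n(X)_{(p)}\longrightarrow H^{2i-n}(X,\Z(i))_{(p)},
\end{align*}
with the following properties.
\begin{enumerate}[(i)]
\item We have $\eps s_i=N$. The composite of $\pi_nF^i(X)\to K_n(X)_{(p)}$ with $c_i$ is $N\eps$.
\item We have $\psi^gs_i=g^is_i$ and $c_i\psi^g=g^ic_i$.
\item The maps $s=\sum s_i$ and $c=(c_i)$, between $\bigoplus_iH^{2i-n}(X,\Z(i))_{(p)}$ and $K_n(X)_{(p)}$, satisfy $sc=N^2$ and $cs=N^2$.
\end{enumerate}
\end{theo}
\begin{proof}
The integers $N$ and $w^{44}$ differ by a unit of $\Z_{(p)}$, so we may replace $N$ by $w^{44}$. Let $\sigma=\sum\sigma_i:\bigoplus_{i\ge0}H_i\to K_n$. Given $y\in K_n(X)$, choose $x$ with $\sigma x=w^{32}y$, and put $c(y)=w^{16}x$. By Proposition \ref{integral}, $x$ exists and $c(y)$ does not depend on it. Hence $c$ is a natural homomorphism. Put $s_i=w^{40}\sigma_i$. Properties (ii) and (iii), and the first half of (i), are immediate.

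Suppose that $y$ is the image of $\tilde y\in\pi_nF^i(X)$. By Proposition \ref{integral} with $b=i$, we can write $w^{32}\tilde y=\sum_{l\ge i}\sigma_lx_l$. Applying $\eps$ gives $w^{32}\eps\tilde y=w^4x_i$. Thus $c_i(y)=w^{16}x_i=w^{44}\eps\tilde y$.
\end{proof}

\begin{cor}\label{large}
Let $X$ be a regular noetherian scheme of dimension $d$ over an arbitrary field, and let $p>d+2$. Then the motivic spectral sequence of $X$, localized at $p$, degenerates. For every $n\ge0$ there is an isomorphism
$$K_n(X)_{(p)}\cong\bigoplus_iH^{2i-n}(X,\Z(i))_{(p)}$$
that splits the motivic filtration, and under which $\psi^g$ acts on the $i$-th summand by $g^i$.
\end{cor}
\begin{proof}
The prime $p$ is odd and does not divide $N(d)$.
\end{proof}

In the rest of the paper, the groups are no longer localized. Let
$$B_\infty\subset Z_\infty\subset H^{2i-n}(X,\Z(i))$$
be the subgroup of all boundaries and the subgroup of permanent cycles in the motivic spectral sequence. Their quotient is $\gr^iK_n(X)$.

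\begin{cor}\label{global}
Let $X$ be a regular noetherian scheme of dimension $d$ over a field $k$, and let $n,i\geq0$. The following statements hold after inverting $2$. They hold integrally if $k$ has positive characteristic or contains $\Q(\mu_{2^\infty})$.
\begin{enumerate}[(i)]
\item The map $N(d)\ch_i$ sends $K_n(X)$ into the image of $H^{2i-n}(X,\Z(i))$.
\item The projector of $K_n(X)\otimes\Q$ onto its eigenspace of weight $i$, multiplied by $N(d)^2$, preserves the image of $K_n(X)$.
\item The groups $H^{2i-n}(X,\Z(i))/Z_\infty$ and $B_\infty$ are killed by $N(d)$.
\end{enumerate}
\end{cor}
\begin{proof}
Each statement can be checked one prime at a time. By Theorem \ref{main}, the map $c_i\otimes\Q$ kills the eigenspaces of weight different from $i$, and it equals $N\eps$ in weight $i$. So $c_i\otimes\Q=N\ch_i$, and $s_ic_i\otimes\Q$ is $N^2$ times the projector. The group $Z_\infty$ is the image of $\eps$, and $B_\infty$ is the image under $\eps$ of the kernel of $\pi_nF^i\to K_n$. Hence (iii) follows from Theorem \ref{main}(i).
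\end{proof}

\subsection{A lower bound}

\begin{ex}\label{lower}
Let $k=k'(x_1,\dots,x_n)$ be a purely transcendental extension of any field $k'$, and let $X=\P^d_k$, with hyperplane class $\xi$. The projective bundle formula gives
$$H^{n+2d}(X,\Z(n+d))=K_n^M(k)\cdot\xi^d.$$
The iterated residue $K_n^M(k)\to\Z$ sends the symbol $x=\{x_1,\dots,x_n\}$ to $\pm1$. On the other hand,
$$\ch_{n+d}\big(x\cdot[\mathcal O(1)]\big)=\pm\,x\,\xi^d/d!.$$
Therefore, in each degree $n$, an integer that clears the denominators of the Chern character on all smooth varieties of dimension $d$ must be divisible by $d!$.
\end{ex}

\begin{obs}
For $p$ odd, the $p$-adic valuation of $N(d)$ is
$$44\sum_{a\ge0}\Big\lfloor\frac{d+1}{p^a(p-1)}\Big\rfloor,$$
while that of $d!$ is $\sum_{a\ge1}\lfloor d/p^a\rfloor$. So, at the odd primes $p\le d$, the exponent in Theorem \ref{main} is optimal up to an absolute multiplicative constant.
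\end{obs}

\end{document}
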